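\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sm}{\mathfrak{s}}
\newcommand{\nl}{\mathfrak{n}}
\newcommand{\hm}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
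\numberwithin{equation}{section}

\title[Self-similar pinch-off and coalescence]
{Self-similar pinch-off and coalescence \\ for water waves with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The three-dimensional free-boundary Euler equations with surface tension are shown to have smooth self-similar solutions that change topology. For every sufficiently small $\eps>0$ there is an axisymmetric irrotational jet, smooth for $t<T$, whose neck radius is a constant multiple of $(T-t)^{2/3}$ and which converges at time $T$ to a double cone of half-angle $\eps$. Reversed in time, two liquid cones that touch at a point merge and become smooth instantly. The proof couples the slender jet equations to a nonlocal equation for capillary ripples, which is solved by a positive commutator estimate.
\end{abstract}

\maketitle

\section{Introduction}

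Surface tension has a regularizing effect on water waves. A local gain of a quarter of a derivative was proved in \cite{CHS} and \cite{ABZ}. Hur \cite{Hur} showed that localized data gain many derivatives at once, and Zhu \cite{Zhu} gave a microlocal version in all dimensions. The equations are reversible, so a smoothing theorem is also a theorem on the formation of singularities. This is pointed out in \cite{Hur}, with the caveat that the data there are too smooth for the singularity to be of physical interest. A physical singularity was reached very recently in \cite{CCGGP}, where self-similar two-dimensional waves are constructed that form, or round off, a corner of angle close to $\pi$.

This article treats the most familiar singularity caused by surface tension, the breaking of a liquid jet. We prove that the full Euler equations have smooth self-similar jets that pinch off in finite time at the rate $(T-t)^{2/3}$, and that every sufficiently slender symmetric double cone is the final shape of such a jet. Read backward, this is a gain of regularity from an initial domain whose boundary is not even a manifold. The precise statements are Theorem~\ref{T:main} and Corollary~\ref{C:main}.

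\subsection*{Formulation}
An incompressible, inviscid and irrotational liquid fills $\Omega(t)\subset\R^3$ and is surrounded by vacuum. Density and surface tension equal one, and gravity is neglected. The velocity potential $\Phi$ satisfies
\begin{equation}\label{E:euler}
\Delta\Phi=0\ \text{ in }\Omega(t),\qquad
V_n=\p_n\Phi,\quad \Phi_t+\tfrac12|\nabla\Phi|^2+\kappa=0\ \text{ on }\p\Omega(t).
\end{equation}
Here $n$ is the outer normal, $V_n$ is the normal speed of the surface, and $\kappa$ is the sum of the principal curvatures, positive for a cylinder. We write $\x=(x,\x')\in\R\times\R^2$ and $r=|\x'|$. The scaling of \eqref{E:euler} suggests the ansatz
\begin{equation}\label{E:ansatz}
\Omega(t)=t^{2/3}\Omega,\qquad \Phi(\x,t)=t^{1/3}\phi(t^{-2/3}\x),\qquad \Omega=\{r<h(x)\}.
\end{equation}
We look for $h>0$ with $h(x)\sim|x|\tan\eps$ at infinity.

\subsection*{Self-similar flows revisited}
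The exponent $2/3$ is due to Keller and Miksis \cite{KM}. Computations show that it governs the pinch-off of an inviscid liquid \cite{CS,DHL,LL}, the recoil that follows \cite{SL}, and the merging of conical drops \cite{BGB}. Ting and Keller \cite{TK} studied similarity solutions of the one-dimensional slender jet equations of \cite{Lee}. As noted in \cite{CCGGP}, no pinch-off or coalescence profile had been shown to exist for \eqref{E:euler}. The profiles of \cite{CCGGP}, and the axisymmetric extension outlined there, are small perturbations of a half-space.

The Cauchy problem for jets is studied in \cite{HK,Yan}, and the dynamics near a cylinder in \cite{SY}. Singularities of other kinds are known for the Euler equations with surface tension. In a splash \cite{CCFGG} the surface touches itself but stays smooth. In the cavity collapse of \cite{LY} inertia dominates, and the same singularity occurs without surface tension. Self-similar pinch-off was recently proved for surface diffusion \cite{Whe}, which is parabolic.

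\subsection*{Method of slow variables and ripples}
For a slender jet the profile equations reduce formally to ordinary differential equations. These have an orbit that runs from a neck to a cone. The reduction is singular, however. In the self-similar frame the liquid streams toward the neck, and at each point there is a capillary wave that stands still in this stream. With the local radius as the unit of length, its wave number $k$ solves
\begin{equation}\label{E:rayleigh}
\Lambda(k):=1+(k^2-1)\frac{I_1(k)}{kI_0(k)}=M.
\end{equation}
This is Rayleigh's dispersion relation \cite{Ray}, in which $I_0,I_1$ are modified Bessel functions and $M-1$ is the local Weber number. The linearized problem is therefore resonant everywhere. Worse, $M$ grows like $|x|^3$, so a small change of the profile changes the phase of these ripples by an unbounded amount.

We allow the ripples, as Beale \cite{Bea} did for solitary waves. In conformal coordinates the Bernoulli equation takes the $\sinh$ form familiar from Crapper's waves \cite{Cra,OS}, and so its growing terms have no quadratic part. It becomes
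\[
\big(\Lambda(D)-M-b\KK\big)v=F,
\]
where $b\KK$ is a small term that makes the ripples decay along the cone. The coefficient $M$ is taken from the unknown solution itself, which removes the difficulty with the phase. We solve this equation by a positive commutator estimate and duality, following the classical method for operators of principal type \cite[Section 26.1]{Hor}. A topological fixed point theorem closes the argument.

\subsection*{Remarks upon the scope}
Like the cones they approach, our jets are unbounded and have infinite energy. The limiting velocity is homogeneous of degree $-1/2$, and we do not claim that it vanishes. Our function spaces allow ripples in the far field, and we do not decide whether they are present. The profile seen in the simulations of \cite{DHL} is asymmetric and overturned, and it is not one of ours. We prove neither uniqueness nor stability.

\section{Formulation and preliminaries}

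The profile equations are written in conformal coordinates and the slow variables are separated. Norms and operators are introduced. The nonlocal terms are expanded.

\subsection{Formulations}
Put $\chi=\phi-|\x|^2/3$. Then \eqref{E:ansatz} solves \eqref{E:euler} if and only if
\begin{equation}\label{E:profile}
\Delta\chi=-2\ \text{ in }\Omega,\qquad
\p_n\chi=0,\quad \kappa+\tfrac12|\nabla\chi|^2=\tfrac19|\x|^2-\tfrac13\chi\ \text{ on }\p\Omega.
\end{equation}
We parametrize a meridian section of $\Omega$ by an odd conformal map $Z=x+ir$ of the strip $\{\zeta=\xi+i\eta:|\eta|<1\}$, real on the real axis. Let $W=\log Z'$ and $W(\xi+i)=\tau+i\theta$, so that $\theta$ is the slope angle of the surface. Except in $Z'$, on symbols and on $h$, a prime denotes $\p_\xi$, and $D=-i\p_\xi$. Then
\[
W=\WW\tau,\qquad \Re W=\sC\tau,\qquad \Im W=\eta\sR\tau',\qquad \theta=\HH\tau,
\]
where
\[
\WW=\frac{e^{-\eta D}}{\cosh D},\qquad \sC=\frac{\cosh\eta D}{\cosh D},\qquad
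\sR=\frac{\sinh\eta D}{\eta D\cosh D},\qquad \HH=i\tanh D.
\]
Note that $\sR f$ is the average of $\sC f$ over $[0,\eta]$.

We regard even functions of $\eta$ as axisymmetric functions on the solid unit cylinder $\mathcal C\subset\R^3$ with radial variable $\eta$. From now on $\nabla$ and $\Delta$ refer to $\mathcal C$. With $\ell=\log(\Im Z/\eta)$ and $J=|e^W|^2$, the first two equations in \eqref{E:profile} read
\begin{equation}\label{E:neumann}
\Delta\chi+\nabla\ell\cdot\nabla\chi=-2J\ \text{ in }\mathcal C,\qquad \chi_\eta=0\ \text{ at }\eta=1.
\end{equation}
Since $\kappa=r^{-1}\cos\theta-e^{-\tau}\theta'$, the third reads
\begin{equation}\label{E:bernoulli}
-\theta'+\frac{\Re e^W}{\Im Z}=Be^\tau-\tfrac12P^2e^{-\tau},\qquad
B=\tfrac19|Z|^2-\tfrac13\chi,\quad P=-\chi_\xi\quad\text{at }\eta=1.
\end{equation}
Let $\la\cdot\ra$ be the mean over a cross-section of $\mathcal C$, and $\Pi f=f-\la f\ra$. Let $\bar\sR f=\la\sR f\ra$ and $\bar\sC f=\la\sC f\ra$. Write $\chi=\bar\chi(\xi)+\hat\chi$ with $\la\hat\chi\ra=0$, and $U=-\bar\chi'$. Then \eqref{E:neumann} splits into
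\begin{gather}
\Delta\hat\chi+\Pi(\nabla\ell\cdot\nabla\hat\chi)=\Pi(U\ell_\xi-2J),\qquad \hat\chi_\eta|_{\eta=1}=0,\qquad \la\hat\chi\ra=0,\label{E:chihat}\\
U'+U\la\ell_\xi\ra=\la2J+\nabla\ell\cdot\nabla\hat\chi\ra.\label{E:U}
\end{gather}

The slow variables are
\[
X=Z|_{\eta=0},\qquad m=Ue^{\bar\sR\tau},\qquad \bar B=\tfrac19X^2-\tfrac13\bar\chi.
\]
They determine an approximate radius $H>0$ by $H^{-1}+\frac12m^2H^{-4}=\bar B$. We write
\[
\tau=\lambda+u,\qquad \lambda=\log H,\qquad Q=H\bar B^{1/2}.
\]
The relations $X'=e^{W}|_{\eta=0}$, \eqref{E:U} and $\bar\chi'=-U$ are equivalent to
\begin{equation}\label{E:slow}
X'=H(1+e_1),\qquad m'=2H^3(1+e_2),\qquad \bar B'=2Q(g+e_3)
\end{equation}
with $e=(e_1,e_2,e_3)$ equal to $\hat e$, where
\begin{equation}\label{D:e}
\begin{gathered}
\hat e_1=e^{W-\lambda}|_{\eta=0}-1,\qquad
\hat e_3=\tfrac19a\hat e_1+\tfrac16p\big(e^{\lambda-\bar\sR\tau}-1\big),\\
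\hat e_2=\tfrac12e^{\bar\sR\tau-3\lambda}\big\la U(\sR\tau'-\ell_\xi)+2J+\nabla\ell\cdot\nabla\hat\chi\big\ra-1.
\end{gathered}
\end{equation}
Here we have used the notation
\[
a=\frac{X}{\bar B^{1/2}},\quad p=\frac{m}{QH},\quad c=\frac{H}{\bar B^{1/2}},\quad
g=\frac a9+\frac p6,\quad \mu=H\bar B=\frac1{1-p^2/2}.
\]
For $e=0$, \eqref{E:slow} is the self-similar slender jet system. Differentiating the identities $p\mu^2=m\bar B^{3/2}$ and $c=\mu\bar B^{-3/2}$, we turn \eqref{E:slow} into
\begin{equation}\label{E:apc}
a'=c\big(1+e_1-a(g+e_3)\big),\qquad p'=c\big(1-\tfrac12p^2\big)\Psi,\qquad c'=c^2\big(p\Psi-3(g+e_3)\big),
\end{equation}
where $\Psi=\big(2+2e_2+3p(g+e_3)\big)/(1+\frac32p^2)$. Conversely, a solution of \eqref{E:apc} with $p^2<2$ and $c>0$ gives one of \eqref{E:slow}, through $\bar B=(\mu/c)^{2/3}$ and $H=(c^2\mu)^{1/3}$. Moreover
\begin{equation}\label{E:mu}
(\log\mu)'=cp\Psi,\qquad \lambda'=c\big(p\Psi-2(g+e_3)\big).
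\end{equation}
We denote by $\gamma=2c(p-g)/(1+\frac32p^2)$ the value of the last expression at $e=0$.

\subsection{Assorted properties of norms and operators}
There are three parameters. First $K$ is taken large, then $N$ large depending on $K$, and then $\eps$ small depending on both. The constant $C$, and those implied by $\lesssim$, $\asymp$ and $O$, are independent of all three. The constant $C_K$ may depend on $K$, but not on $N$ or $\eps$. Set
\[
\delta=N\eps^{3/2},\qquad s=\eps\xi,\qquad b=3\eps\tanh s,
\]
\[
d=\tfrac12+K\sech s,\qquad \Theta=\int_0^sd\,ds,\qquad w=\Big(\frac{d\cosh^3s}{\cosh\Theta}\Big)^{1/2}.
\]
Up to factors $C_K$, the weight $w$ is comparable to $e^{5|s|/4}$. For functions on $\R$, on the strip or on $\mathcal C$, let $\Omega_j$ be the part of the domain where $|\xi-j|\leq1$, and define
\[
\|f\|_\rho^2=\sum_{j\in\mathbb Z}w|_{\xi=j}^2\,\|f\|_{C^\rho(\Omega_j)}^2,\qquad
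|f|_\rho=\sup_j\|f\|_{C^\rho(\Omega_j)}.
\]
Thus $|f|_\rho\leq C_K\|f\|_\rho$. We write $f=O_\rho(A)$ if $\|f\|_\rho\lesssim A$. Error terms are of three kinds:
\begin{itemize}
\item $f$ is \emph{small}, written $\sm$, if $\|f\|_{1/2}\leq C_K\eps^{3/2}$;
\item $f$ is \emph{negligible}, written $\nl$, if $\|f\|_{1/2}\leq C_K\eps^{5/2}$;
\item $f$ is \emph{harmless}, written $\hm$, if $f=f_1+f_2$ with $\|f_1\|_{3/2}\lesssim\eps\delta$ and $\|f_2/d\|_{1/2}\lesssim\eps\delta/K$.
\end{itemize}
By the order in which the parameters are chosen,
\[
\text{negligible}\ \Rightarrow\ \text{harmless}\ \Rightarrow\ O_{1/2}(\eps\delta)\ \Rightarrow\ \text{small}\ \Rightarrow\ \|\cdot\|_{1/2}\leq\delta/K.
\]
If $f=O_{1/2}(\delta)$, then $\eps f\sech s$ is harmless, and $ff_1$ is negligible whenever $|f_1|_{1/2}\leq C_K\delta$. Also $\eps\sm=\nl$. These rules will be used without comment.

A \emph{multiplier of order $\nu$} is a function $n(k)$, holomorphic in a strip around $\R$, with $|\p_k^jn|\leq C_j(1+|k|)^{\nu-j}$ there. A positive weight is \emph{slowly varying} if its logarithmic derivative is bounded by $C_K\eps$. The following standard facts hold in norms with any slowly varying weight. The constants do not depend on the weight, because all the kernels decay exponentially at a fixed rate.
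\begin{itemize}
\item[(a)] $n(D)$ maps $H^\nu$ to $L^2$, and $C^{\rho+\nu}$ to $C^\rho$ for positive non-integer exponents. If $f$ is a smooth function of $s$, then $[n(D),f]=-if'\,n'(D)$ up to an operator of order $\nu-2$ and relative size $\eps^2$.
\item[(b)] $\WW$, $\sC$ and $\sR\p_\xi$ preserve $C^{1/2}$, and $\sR$ maps $C^{1/2}(\R)$ to $C^{3/2}(\mathcal C)$. This is Schauder theory for harmonic functions in a strip.
\item[(c)] Let $\GG$ be the inverse of the Neumann Laplacian on functions on $\mathcal C$ with zero cross-sectional means. It maps $C^\rho$ to $C^{\rho+2}$ for $\rho=\frac12,\frac32$.
\end{itemize}
In particular $\eps n(D)O_{1/2}(\delta)$ is harmless if $n$ has order $-1$. Harmless terms are preserved by multipliers of order $0$, and by multiplication by any $f$ with $|f|_{3/2}\lesssim1$.

By the asymptotic expansions of $I_0$ and $I_1$, the functions $\bar\sR$, $\bar\sC$ and
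\[
\sigma=\tanh k\,\frac{I_0(k)}{I_1(k)}-1
\]
are even multipliers of order $-1$, and $(1+\sigma)^{-1}$ has order $0$. The function $\Lambda$ of \eqref{E:rayleigh} has order $1$, with $\Lambda(k)=|k|+\frac12+O(|k|^{-1})$ and $\Lambda(0)=\frac12$. A direct calculation gives
\begin{equation}\label{E:A}
\sA+\sigma=\Lambda(1+\sigma),\qquad\text{where }\sA=k\tanh k+1-k^{-1}\tanh k.
\end{equation}
We set $\KK=i\Lambda'(D)$. Both $\KK-\HH$ and $(\Lambda-\frac12)\p_\xi^{-1}+\HH$ have order $-1$.

If $j_n$ are the positive zeros of the Bessel function $J_0$, then $I_1/(kI_0)=\sum2/(k^2+j_n^2)$. Hence $k\Lambda'(k)>0$ for $k\neq0$. Considering $|k|\leq\frac12$, where $\Lambda<1$, and $|k|\geq\frac12$ separately, we find $0<\nu_1\leq\nu_0$ such that
\begin{equation}\label{E:positive}
k\Lambda'(k)\geq\nu_0(\Lambda(k)-1)+\nu_1\qquad(k\in\R).
\end{equation}

\begin{lemma}\label{L:trace}
At $\eta=1$ we have $\p_\xi\GG\Pi\sR u'=(\sigma-\bar\sR)u$ and $\p_\xi^2\GG\Pi\sC u=\frac12u+n(D)u$, where $n$ has order $-1$.
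\end{lemma}

\begin{proof}
By Green's formula, the trace of $\GG\Pi(f(\eta)e^{ik\xi})$ is $e^{ik\xi}$ times
\[
\frac{\la f\ra}{k^2}-\frac1{kI_1(k)}\int_0^1f(\eta)I_0(k\eta)\eta\,d\eta.
\]
The functions $I_0(z)\sinh z$ and $zI_0(z)\cosh z$ have the primitives
\[
z(I_0\sinh z-I_1\cosh z)\quad\text{and}\quad\tfrac13z^2(I_0\cosh z-I_1\sinh z)+\tfrac13zI_1\cosh z.
\]
So the two symbols are $\sigma-\bar\sR$ and $\frac k3(I_0/I_1-\tanh k)+\frac13-\bar\sC$. Finally, $I_0/I_1=1+\frac1{2k}+O(k^{-2})$ as $k\to+\infty$.
\end{proof}

\subsection{Estimates of the slow variables}
We regard $Y=(a,p,c/\eps)$ as a function of $s$. Then $\eps$ disappears from \eqref{E:apc}. Put $Y_\pm=(\pm3/\sqrt2,\pm\sqrt2,3/\sqrt2)$.

\begin{lemma}[The slender jet]\label{L:slender}
For $e=0$, \eqref{E:apc} has a smooth solution $Y^0(s)$, $s\in\R$, with $a,p$ odd, $c$ even and positive, and $Y^0-Y_\pm=O(e^{-3|s|/2})$ as $s\to\pm\infty$.
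\end{lemma}

\begin{proof}
In the time variable $\int c\,d\xi$ the equations for $(a,p)$ are autonomous. Start at $(0,0)$. The rectangle $0\leq a\leq3$, $0\leq p<\sqrt2$ is forward invariant, and $\Psi\geq\frac12$ in it. So $p\to\sqrt2$. Then $\dot a=1-a^2/9-ap/6$ forces $a\to3/\sqrt2$. At this point $g=\sqrt2/3$ and $\Psi=1$, and the linearization is triangular with eigenvalues $-1/\sqrt2$ and $-\sqrt2$. The convergence is therefore exponential. Since $p\Psi-3g$ vanishes at the limit, $c$ has a positive limit. We normalize $c$ so that this limit is $3\eps/\sqrt2$. In the variable $s$ the eigenvalues become $-\frac32$ and $-3$. Extend to $s<0$ by parity.
\end{proof}

A superscript $0$ denotes quantities computed from $Y^0$. At $Y_\pm$, with $e=0$,
\begin{equation}\label{E:limits}
\gamma=\pm\eps,\qquad c=a\gamma,\qquad cp=ca\cdot\tfrac23=\pm3\eps,\qquad (\log\mu)'=\pm3\eps.
\end{equation}

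Let $\mathfrak B$ be the set of triples $(e,u,v)$ of real functions on $\R$, with $e_3$ odd and the other components even, such that
\begin{equation}\label{D:ball}
\begin{gathered}
e=e^\flat+e^\sharp,\qquad\|e^\flat\|_{3/2}\leq C_0\delta,\qquad\|e^\sharp\|_{1/2}\leq\delta/K,\\
\|u\|_{1/2}\leq\delta,\qquad\|v\|_{1/2}+\|v\cosh^{3/2}s\|_0\leq\delta/\sqrt K.
\end{gathered}
\end{equation}
The absolute constant $C_0$ is fixed in Proposition~\ref{P:remainders}. From now on $(e,u,v)$ is an arbitrary element of $\mathfrak B$. We do not assume that $e=\hat e$.

\begin{lemma}\label{L:slow}
The system \eqref{E:apc} has a solution $Y$ with the parities and limits of $Y^0$, which is unique near $Y^0$ in $H^1(e^{5|s|/2}ds)$. It has the following properties.
\begin{itemize}
\item[(i)] $\|Y-Y^0\|_{3/2}+|\mu/\mu^0-1|_{3/2}+|Q/Q^0-1|_{3/2}\leq C_K\delta$, and $\mu\asymp\cosh^3s$.
\item[(ii)] If $f$ is smooth and $f(Y_\pm)=0$, then $|f(Y)\cosh s|_{1/2}\lesssim1$. Moreover $\eps^2f(Y)$ is small, and its derivative is negligible.
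\item[(iii)] $\lambda'=\gamma+\hm$ and $\gamma'=\gamma_1+\nl$, where $\gamma_1$ is small and $\gamma_1'$ is negligible.
\item[(iv)] If $n$ is an even multiplier of order at most $1$, then $(n(D)-n(0))\lambda=f+\hm$, where $f$ is small and $f'$ is negligible. If the order is at most $0$, then $(n(D)-n(0))\lambda$ has a harmless derivative.
\end{itemize}
\end{lemma}

\begin{proof}
Work on $s\geq0$ with the measure $e^{5s/2}ds$. Linearize \eqref{E:apc} at $Y=Y^0$, $e=0$. The coefficient matrix converges exponentially to one with eigenvalues $-\frac32,-3,0$. So the linearized operator maps $H^1$ onto $L^2$ with a two-dimensional kernel \cite{Cop}. We add the conditions $a(0)=p(0)=0$. The homogeneous solutions that satisfy them are the multiples of
\[
\p_\varkappa\big(a^0(\varkappa s),p^0(\varkappa s),\varkappa c^0(\varkappa s)/\eps\big)\big|_{\varkappa=1}.
\]
The last component does not tend to zero, so the linearized boundary value problem is an isomorphism. The $L^2$ norm of $e$ is at most $C_K\eps^{1/2}\delta$. By the implicit function theorem there is a locally unique solution, and $\|Y-Y^0\|_{H^1}\leq C_K\eps^{1/2}\delta$. The equation for $p$ keeps $p^2<2$. Extend by parity.

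Sobolev's inequality on intervals of length $\eps$ in $s$ gives $\|Y-Y^0\|_0\leq C_K\delta$. The equation upgrades this to $\|\cdot\|_{3/2}$. Integrating \eqref{E:mu} and using $Q=c^{1/3}\mu^{2/3}$ completes (i).

Next, $\|f(Y^0)\|_{1/2}\leq C_K\eps^{-1/2}$, because $\frac32>\frac54$. Also $f(Y)'=\eps f_1(Y)+O_{1/2}(\eps\delta)$ with $f_1(Y_\pm)=0$. This proves (ii), and the claim on $\gamma'$. The difference $\lambda'-\gamma$ is linear in $e$ with coefficients $\eps f_2(Y)$, where $f_2$ is smooth. It is harmless by \eqref{D:ball}. For (iv), write $n-n(0)=ikn_1=(ik)^2n_2$. Then $(n(D)-n(0))\lambda=n_2(D)\gamma'+n_1(D)(\lambda'-\gamma)$, and (iii) applies.
\end{proof}

\subsection{Estimates of $\ell$, $P$ and $B$}
The solution $Y$ determines $X,m,\bar B,H$ and $Q$. We then define
\[
\tau=\lambda+u,\quad W=\WW\tau,\quad Z=X+i\int_0^\eta e^W\,d\eta,\quad
U=me^{-\bar\sR\tau},\quad\bar\chi=\tfrac13X^2-3\bar B,
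\]
and $\ell$ and $J$ as before. We also put
\[
\omega=W-\lambda-i\eta\gamma,\qquad
\NN=\frac{\Re e^W}{\Im Z}\Big|_{\eta=1}-1-\Big(1-\frac{\tanh D}{D}\Big)\tau.
\]

\begin{lemma}[Estimates of the geometry]\label{L:geometry}
We have $|\nabla\ell-(\gamma,0)|_{1/2}\leq C_K\delta$, and
\begin{gather*}
\omega=\WW u+\sm,\qquad J=H^2(1+2\sC u+\sm),\qquad\sR\tau'=\gamma+\sR u'+\hm,\\
\ell_\xi=\sR\tau'+\gamma(\sC-\sR)u+\nl,\qquad\NN=\gamma\cot\gamma-1-\gamma\HH u+\hm.
\end{gather*}
\end{lemma}

\begin{proof}
For $j\in\mathbb Z$ write $\lambda=\lambda(j)+\gamma(j)(\xi-j)+\lambda_j$. Since $\WW\xi=\zeta$,
\begin{gather*}
W=\lambda(j)+\gamma(j)(\zeta-j)+\WW(\lambda_j+u),\\
\omega-\WW u=\WW\lambda_j-\lambda_j-i\eta(\gamma-\gamma(j)).
\end{gather*}
The function $\lambda_j$ is controlled by $\gamma'$ and $\lambda'-\gamma$, which are small. This gives the expansion of $\omega$, and hence that of $J$.

For the affine part of $W$ we would have $\ell=\gamma(j)\xi+\log\frac{\sin\gamma(j)\eta}{\gamma(j)\eta}+\text{const}$. Locally, $\ell\in C^{3/2}(\mathcal C)$ depends smoothly on the holomorphic function $W\in C^{1/2}$. The bound for $\nabla\ell$ follows. The symbol of $\sR-1$ vanishes to second order at $k=0$. So $(\sR-1)\gamma$ is negligible by Lemma~\ref{L:slow}(iii). Also $\sR(\lambda'-\gamma)=O_{3/2}(\eps\delta)$. This gives the expansion of $\sR\tau'$.

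Let $\omega=\omega_1+i\omega_2$ and $\beta=\Im W=\eta\gamma+\omega_2$. Then
\[
\ell_\xi=\frac{\Im e^W}{\Im Z}=\sR\tau'\cdot\frac{e^{\omega_1}\beta^{-1}\sin\beta}{\eta^{-1}\int_0^\eta e^{\omega_1}\cos\beta\,d\eta}.
\]
The last fraction equals $1$ exactly when $\omega=0$. By Taylor's formula it equals $1+\omega_1-\eta^{-1}\int_0^\eta\omega_1+\sm$, that is, $1+(\sC-\sR)u+\sm$. This gives the expansion of $\ell_\xi$. In the same way,
\[
\frac{\Re e^W}{\Im Z}\Big|_{\eta=1}
=\gamma\cot\gamma+\Big(\omega_1|_{\eta=1}-\int_0^1\omega_1\Big)-\gamma\Big(\omega_2|_{\eta=1}-\int_0^1\eta\omega_2\Big)+\nl.
\]
The first bracket is exactly $(1-D^{-1}\tanh D)\tau$. The second is $\HH u+n(D)u+\sm$, with $n$ of order $-1$.
\end{proof}

We define $\hat\chi$ by \eqref{E:chihat}, and at $\eta=1$ we set
\[
P=U-\hat\chi_\xi,\qquad B=\bar B+\tfrac19(|Z|^2-X^2)-\tfrac13\hat\chi.
\]

\begin{lemma}[Estimates of $P$ and $B$]\label{L:PB}
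Problem \eqref{E:chihat} has a unique solution with $\|\hat\chi/Q^0\|_{5/2}<\infty$, and $\hat\chi/Q^0=O_{5/2}(\delta)$. Moreover
\[
P/Q=p(1-\sigma u)+P_1,\qquad B/\bar B=1+B_1,
\]
where $P_1$ and $B_1$ are small, and
\[
P_1'=\big(2c-\tfrac12p\gamma\big)u+\hm,\qquad B_1'=\tfrac29ac\,u+\hm.
\]
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the class of small functions with a harmless derivative. Since $U=Qp\exp(-\bar\sR u-(\bar\sR-1)\lambda)$, Lemma~\ref{L:slow}(iv) gives
\begin{equation}\label{E:UQ}
U/Q\in p(1-\bar\sR u)+\mathcal S.
\end{equation}
The operator $\Pi$ kills functions of $\xi$ alone, $H^2=Qc$, and $\gamma\sR u$ is harmless. So by Lemmas~\ref{L:slow}(i) and~\ref{L:geometry},
\[
\Pi(U\ell_\xi-2J)=Q^0\big(p^0\Pi\sR u'+(p^0\gamma^0-4c^0)\Pi\sC u+\hm\big).
\]
As $|\nabla\ell|_{1/2}\lesssim\eps$, a Neumann series gives existence, uniqueness and the bound for $\psi:=\hat\chi/Q^0$. Then $\Pi(\nabla\ell\cdot\nabla\hat\chi)=\gamma\hat\chi_\xi+Q^0\nl=Q^0\hm$. The commutators of $\Delta$ with the smooth functions $Q^0,p^0,\gamma^0,c^0$ produce terms that are $O_{3/2}(\eps\delta)$. Hence
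\[
\psi=p^0\GG\Pi\sR u'+(p^0\gamma^0-4c^0)\GG\Pi\sC u+\GG\Pi\hm.
\]
By (c), the trace of $\p_\xi\GG\Pi\hm$ lies in $\mathcal S$. So do the terms in which $\p_\xi$ falls on a smooth coefficient. Dropping the superscripts $0$ costs $C_K\delta^2$ in $\|\cdot\|_{3/2}$. Lemma~\ref{L:trace} now gives, at $\eta=1$,
\[
\hat\chi_\xi/Q\in p(\sigma-\bar\sR)u+(p\gamma-4c)\p_\xi\GG\Pi\sC u+\mathcal S.
\]
Subtract this from \eqref{E:UQ}, and use the second part of Lemma~\ref{L:trace}. This proves the claims on $P$.

Next, $\hat\chi/\bar B=c\hat\chi/Q\in\mathcal S$. With $z=\int_0^1e^{i\eta\gamma+\omega}d\eta$ we have $Z|_{\eta=1}=X+iHz$, and so
\begin{equation}\label{E:Z2}
(|Z|^2-X^2)/\bar B=-2ac\Im z+c^2|z|^2.
\end{equation}
If $z$ is replaced by $z_0=(e^{i\gamma}-1)/(i\gamma)$, the right side becomes $2\gamma^{-2}(1-\cos\gamma)\,c(c-a\gamma)$. This lies in $\mathcal S$, by \eqref{E:limits} and Lemma~\ref{L:slow}(ii). Further, $z-z_0=O_{1/2}(\delta)$. The Cauchy--Riemann equations give $z'=-i[e^{i\eta\gamma+\omega}]_{\eta=0}^{\eta=1}-\lambda'z$, and the terms of order zero in $\omega$ cancel up to $\lambda'-\gamma$. Hence
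\[
(z-z_0)'=-i(u+i\HH u-\sech(D)u)+\sm.
\]
So \eqref{E:Z2} is small, and its derivative is $2ac\,u+\hm$.
\end{proof}

\section{Reformulation and the main result}

The Bernoulli equation is recast as an equation for the ripples. The main result is stated. The remainders are estimated.

\subsection{Reformulation}
Let $\tilde B=B/\bar B$ and $\tilde P=P/Q$. The right side of \eqref{E:bernoulli} is $\mu(\tilde Be^u-\frac12\tilde P^2e^{-u})$. It is increasing in $u$. Let $u_*$ be the value of $u$ at which it equals $1$, with $\tilde B$ and $\tilde P$ held fixed. That is,
\begin{equation}\label{D:ustar}
\tilde Be^{u_*}-\tfrac12\tilde P^2e^{-u_*}=1-\tfrac12p^2.
\end{equation}
With $M=(1+2\mu^2\tilde B\tilde P^2)^{1/2}$, equation \eqref{E:bernoulli} becomes
\begin{equation}\label{E:sinh}
\sA\tau+\NN=M\sinh(u-u_*)+\cosh(u-u_*)-1.
\end{equation}
Define
\begin{gather*}
E=u_*+(1-M^{-1})\sigma u,\qquad\tilde v=v-M^{-1}\sigma u,\\
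\NN_1=M(\sinh\tilde v-\tilde v)+\cosh\tilde v-1.
\end{gather*}
Suppose that $v=(1+\sigma)u-E$. Then $u-u_*=\tilde v$, and the right side of \eqref{E:sinh} is $Mv-\sigma u+\NN_1$. By \eqref{E:A}, equation \eqref{E:sinh} then says that $Lv=F$, where
\[
L=\Lambda-M-b\KK,\qquad F=\NN_1-\NN-\sA\lambda-\Lambda E-b\KK\big((1+\sigma)u-E\big).
\]
It therefore suffices to find $(e,u,v)\in\mathfrak B$ such that
\begin{equation}\label{E:system}
e=\hat e,\qquad u=(1+\sigma)^{-1}(v+E),\qquad Lv=F.
\end{equation}
Indeed, if $e=\hat e$, then $Z$ is the holomorphic primitive of $e^W$, and $\chi=\bar\chi+\hat\chi$ solves \eqref{E:neumann}. The other two equations give \eqref{E:bernoulli}.

\subsection{Statement of the main result}
Let $\mathrm P_{1/2}$ denote the Legendre function of degree $1/2$.

\begin{theorem}[The main result]\label{T:main}
There is $\eps_0>0$ with the following property. For every $\eps\in(0,\eps_0)$ there are an even positive function $h\in C^\infty(\R)$ and an axisymmetric function $\phi\in C^\infty(\overline\Omega)$, even in $x$, such that \eqref{E:ansatz} solves \eqref{E:euler} for all $t>0$. They satisfy $\min h\asymp\eps^{2/3}$ and $|h'|\lesssim\eps$. As $x\to+\infty$, with constants that depend on $\eps$,
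\begin{equation}\label{E:far}
\begin{gathered}
h=x\tan\eps+O(x^{-1/4}),\qquad h'=\tan\eps+O(x^{-5/4}),\\
h''=O(x^{-3/4}),\qquad|\nabla_\x\phi|=O(x^{-1/4}).
\end{gathered}
\end{equation}
There is a constant $A$ such that $\phi-\phi_*$ is bounded in $\Omega$, where
\[
\phi_*=A|\x|^{1/2}\,\mathrm P_{1/2}(|x|/|\x|).
\]
\end{theorem}

\begin{corollary}[Pinch-off and coalescence]\label{C:main}
Let $\eps\in(0,\eps_0)$, let $T\in\R$, and let $\Omega_*=\{r<|x|\tan\eps\}$.
\begin{itemize}
\item[(i)] There is a smooth solution of \eqref{E:euler} for $t<T$ whose domain is a connected jet, with bounded velocity and bounded principal curvatures at each time. Its least radius, its greatest speed and its greatest curvature are positive constant multiples of
\[
(T-t)^{2/3},\qquad(T-t)^{-1/3},\qquad(T-t)^{-2/3},
\]
respectively. As $t\uparrow T$ the radius converges to $|x|\tan\eps$ uniformly on $\R$, and in $C^1$ away from $x=0$. Also $\sup_{\Omega(t)}|\Phi+\phi_*|\to0$. So the jet breaks at one point, into the two components of $\Omega_*$.
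\item[(ii)] There is a solution of \eqref{E:euler}, smooth and connected for every $t>0$, that attains the initial data $(\Omega_*,\phi_*)$ in the same sense.
\end{itemize}
\end{corollary}

\begin{proof}
For (ii), take \eqref{E:ansatz}. By Theorem~\ref{T:main} and homogeneity, the errors in the radius and in the potential are $O(t^{2/3})$ and $O(t^{1/3})$. For (i), take $\Omega(T-t)$ and $-\Phi(\x,T-t)$. The velocity does not vanish identically, because $\p_n\phi=\frac23h(0)$ at $x=0$.
\end{proof}

\subsection{Estimates of $\hat e$, $E$ and $F$}

\begin{proposition}\label{P:remainders}
There is an absolute constant $C_0$ such that the following hold for all $(e,u,v)\in\mathfrak B$.
\begin{itemize}
\item[(i)] $\hat e=\hat e^\flat+\sm$ with $\|\hat e^\flat\|_{3/2}\leq C_0\delta$.
\item[(ii)] $M$ is even, and
\begin{equation}\label{E:M}
1\leq M\asymp\cosh^3s,\qquad|M'/M|_{1/2}\lesssim\eps,\qquad|M'/M-b|\leq C\eps\sech s+C_K\delta.
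\end{equation}
\item[(iii)] $E$ is small, and $E'=\frac23bu+\hm$.
\item[(iv)] $F=F_1+F_2$, where
\[
\|M^{-1/2}F_1\|_0\lesssim\delta/K,\qquad\|F_1'\|_{1/2}\lesssim\eps\delta,\qquad\|F_2/d\|_{1/2}\lesssim\eps\delta/K.
\]
\end{itemize}
\end{proposition}

\begin{proof}
(i) Since $\la\hat\chi_\xi\ra=0$,
\[
\la\nabla\ell\cdot\nabla\hat\chi\ra=\la(\nabla\ell-(\gamma,0))\cdot\nabla\hat\chi\ra=Q^0\nl=H^2\sm.
\]
Insert this, \eqref{E:UQ} and Lemma~\ref{L:geometry} in \eqref{D:e}. Up to small terms, the components of $\hat e$ are
\[
\sech(D)u,\qquad(\bar\sR+2\bar\sC)u-\frac{p\gamma}{2c}(\bar\sC-\bar\sR)u,\qquad\frac a9\sech(D)u-\frac p6\bar\sR u.
\]
These multipliers have order $-1$. By Lemma~\ref{L:slow}(i), the coefficients are bounded in $|\cdot|_{3/2}$ by an absolute constant. So $C_0$ can be chosen independently of the constant in \eqref{D:ball}.

(ii) Let $M_0=\mu(1+\frac12p^2)$. Then
\[
\frac{M^2}{M_0^2}=\frac{(1-\frac12p^2)^2+2\tilde B\tilde P^2}{(1+\frac12p^2)^2},
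\]
which equals $1$ when $\tilde B=1$ and $\tilde P=p$. By Lemma~\ref{L:PB}, $M/M_0=1+O_{3/2}(\delta)$. Now use \eqref{E:mu}, \eqref{E:limits} and Lemma~\ref{L:slow}(i),(ii).

(iii) By \eqref{D:ustar} and Taylor's formula,
\[
u_*=\frac{p(\tilde P-p)-B_1}{1+\frac12p^2}+O_{3/2}(C_K\delta^2).
\]
Since $1-M_0^{-1}=p^2/(1+\frac12p^2)$, the terms in $\sigma u$ cancel in $E$, and
\[
E=\frac{pP_1-B_1}{1+\frac12p^2}+O_{3/2}(C_K\delta^2).
\]
Hence $E$ is small, and
\[
E'=\frac{2pc-\frac12p^2\gamma-\frac29ac}{1+\frac12p^2}\,u+\hm.
\]
By \eqref{E:limits}, the coefficient at $Y_\pm$ is $\pm\frac12(6-1-1)\eps=\pm2\eps$. By Lemma~\ref{L:slow}(ii) it may be replaced by $\frac23b$, with a harmless error.

(iv) We have $\|\tilde v\|_{1/2}+\|M^{1/2}\tilde v\|_0\lesssim\delta$. The function $\sinh\tilde v-\tilde v$ is cubic in $\tilde v$, so two of its factors absorb $M$. Thus $\|\NN_1\|_{1/2}\leq C_K\delta^2$. By Lemma~\ref{L:geometry}, Lemma~\ref{L:slow} and (iii),
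\begin{align*}
-\NN&=\tfrac13b\HH u+(1-\gamma\cot\gamma)+\hm,\\
-\Lambda E=-\tfrac12E-(\Lambda-\tfrac12)\p_\xi^{-1}E'&=\tfrac23b\HH u-\tfrac12E+\hm,\\
-b\KK\big((1+\sigma)u-E\big)&=-b\HH u+\hm,
\end{align*}
and $\sA\lambda=f+\hm$ with $f$ small and $f'$ negligible. The three terms in $b\HH u$ cancel, so
\[
F=(1-\gamma\cot\gamma)-\tfrac12E-f+\hm.
\]
Split the harmless term as in its definition. Take its second part as $F_2$, and the rest of $F$ as $F_1$. The only term not covered by the preceding estimates is $1-\gamma\cot\gamma=O(\eps^2)$, which does not decay. Its derivative is negligible. Moreover $\|M^{-1/2}\eps^2\|_0\leq C_K\eps^{3/2}$, because $\frac32>\frac54$.
\end{proof}

\section{Pinch-off and coalescence}

The ripple equation is solved by means of an energy estimate for its adjoint. The profile is constructed, and its far field is described.

\subsection{Energy estimates for $L$}
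In this subsection $M$ is any even function that satisfies \eqref{E:M}, and $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and inner product of $L^2(\R,d\xi)$. We write $o(1)$ for quantities that tend to zero with $\eps$ when $K$ and $N$ are fixed.

\begin{lemma}\label{L:L2}
If $wM^{1/2}f\in L^2$, then $Lv=f$ has a distributional solution with
\[
\eps\|wM^{1/2}v\|\lesssim\|wM^{1/2}f/d\|.
\]
\end{lemma}

\begin{proof}
The adjoint of $L$ is $L^*=\Lambda-M+\KK b$. Let
\[
\varpi=(\cosh\Theta)^{1/2}(\cosh s)^{-9/2},\qquad\ft=\tanh\Theta.
\]
For real $\psi\in C_c^\infty(\R)$, put $G=\varpi\psi$ and $S=\varpi L^*\psi$. Since $\varpi'/\varpi=\frac12\eps d\ft-\frac32b$, fact (a) gives
\begin{equation}\label{E:G}
\Lambda G-MG+\nu\KK G=S+\mathcal RG,\qquad\nu=\tfrac12\eps d\ft-\tfrac12b.
\end{equation}
Here $\mathcal R$ has norm at most $C_K\eps^2$ on $L^2$, with any of the weights used below. Let
\[
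\mathcal X=\|(dM)^{1/2}G\|,\qquad\mathcal Y=\|(M/d)^{1/2}S\|.
\]
We claim that $\eps\mathcal X\lesssim\mathcal Y$. By \eqref{E:G} and the ellipticity of $\Lambda$,
\[
\|(d/M)^{1/2}G'\|\lesssim\mathcal X+K\mathcal Y.
\]
Pair \eqref{E:G} with $2\ft G'+\ft'G$, and write $\Lambda_1=D\Lambda'(D)$. The right side contributes at most $C\mathcal Y(\mathcal X+K\mathcal Y)+o(1)\eps\mathcal X^2$. Up to errors $C_K\eps^2\|G\|^2$, the three terms on the left contribute
\[
(\ft'\Lambda_1G,G),\qquad(\ft M'G,G),\qquad(2\nu\ft\Lambda_1G,G).
\]
Since $\ft'=\eps d(1-\ft^2)$, their sum is
\begin{equation}\label{E:comm}
\eps(d\Lambda_1G,G)+\big(\ft(M'G-b\Lambda_1G),G\big).
\end{equation}

Apply \eqref{E:positive} to $d^{1/2}G$, and then use \eqref{E:G} to replace $\Lambda G$ by $MG$. Since $\nu_0(M-1)+\nu_1\geq\nu_1M$,
\[
(d\Lambda_1G,G)\geq(\nu_1-o(1))\mathcal X^2-CK\mathcal X\mathcal Y.
\]
The multiplier $\Lambda_1-\Lambda$ has order $0$. So by \eqref{E:G}, $\Lambda_1G$ is $MG+S$ plus a bounded operator applied to $G$. By \eqref{E:M}, and since $1\lesssim M\sech s$, the second term in \eqref{E:comm} is at most
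\[
C\eps\int(\sech s+o(1))MG^2\,d\xi+C\eps\mathcal X\mathcal Y\leq\eps\big(C/K+o(1)\big)\mathcal X^2+C\eps\mathcal X\mathcal Y
\]
in absolute value. If $K$ is large and $\eps$ is small, we obtain $\eps\mathcal X^2\lesssim\mathcal X\mathcal Y+K\mathcal Y^2$. The claim follows.

Consequently
\[
|(f,\psi)|\lesssim\eps^{-1}\big\|(dM)^{-1/2}\varpi^{-1}f\big\|\,\big\|(M/d)^{1/2}\varpi L^*\psi\big\|.
\]
By the Hahn--Banach and Riesz theorems there is $v$ with $Lv=f$ and
\[
\eps\|(d/M)^{1/2}\varpi^{-1}v\|\lesssim\|(dM)^{-1/2}\varpi^{-1}f\|.
\]
Finally, $(d/M)^{1/2}\varpi^{-1}\asymp wM^{1/2}$.
\end{proof}

\begin{proposition}\label{P:linear}
If $F=F_1+F_2$ is even and real, then $Lv=F$ has an even real solution with
\[
\|v\|_{1/2}+\|M^{1/2}v\|_0\lesssim\|M^{-1/2}F_1\|_0+\frac1{\eps K}\|F_1'\|_{1/2}+\frac1\eps\|F_2/d\|_{1/2}.
\]
\end{proposition}

\begin{proof}
Call the right side $\mathcal Z$. We construct $v=v_1+v_2+v_3$. Since $L$ commutes with reflection, we may take the even part at the end.

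Let $v_1=-F_1/(M-\frac12)$, which obeys the required bound. Then
\[
f:=F-Lv_1=F_2-(\Lambda-\tfrac12)\p_\xi^{-1}v_1'+b\KK v_1.
\]
By \eqref{E:M}, and since $Md\gtrsim K$, we have $\|f/d\|_{1/2}\lesssim\eps\mathcal Z$. In particular $\|f\|_{1/2}\lesssim\mathcal Z$.

Let $(\psi_j)$ be a smooth partition of unity subordinate to $(\Omega_j)$. Mollify $\psi_jf$ at the scale $1/M(j)$, and call the sum of the results $\tilde f$. Locally, $|f-\tilde f|$ and $|\tilde f'|/M$ are bounded by $CM^{-1/2}$ times the $C^{1/2}$ norm of $f$. Thus $v_2=-\tilde f/M$ obeys the required bound. Moreover
\[
f_3:=f-Lv_2=f-\tilde f+(\Lambda-b\KK)(\tilde f/M)
\]
satisfies $\|wM^{1/2}f_3/d\|\lesssim\eps\mathcal Z$, because $\Lambda$ maps $H^1$ to $L^2$.

By Lemma~\ref{L:L2}, $Lv_3=f_3$ has a solution with $\|wM^{1/2}v_3\|\lesssim\mathcal Z$. Now
\[
(\Lambda-M)(\psi_jv_3)=\psi_j(f_3+b\KK v_3)+[\Lambda,\psi_j]v_3,
\]
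and the commutator has order $0$ and an exponentially localized kernel. Apply Lemma~\ref{L:local} with $M_*=M(j)$, after extending $M$ from $\Omega_j$ by constants. Square and sum over $j$ with the weights $w^2M$. This gives
\[
\|v_3\|_{1/2}+\|M^{1/2}v_3\|_0\lesssim\|wM^{1/2}v_3\|+\|wM^{1/2}f_3\|\lesssim\mathcal Z.\qedhere
\]
\end{proof}

\subsection{Construction of the profile}
Give $\mathfrak B$ the topology of locally uniform convergence. It is convex, and it is compact by the Arzel\`a--Ascoli theorem and Fatou's lemma. To $(e,u,v)\in\mathfrak B$ assign the set of all triples
\[
\big(\hat e,\ (1+\sigma)^{-1}(v+E),\ \hat v\big),
\]
where $\hat v$ is even, solves $L\hat v=F$, and satisfies the bound imposed on $v$ in \eqref{D:ball}. This set is convex. It is not empty, because Propositions~\ref{P:remainders} and~\ref{P:linear} give a solution of norm at most $C\delta/K\leq\delta/\sqrt K$. It lies in $\mathfrak B$: use Proposition~\ref{P:remainders}(i) for the first component, and note that the second has norm at most $C(\delta/\sqrt K+\delta/K)\leq\delta$. The parities are preserved.

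The graph of this assignment is closed. Indeed, let a sequence converge in $\mathfrak B$. The corresponding $Y$ and $\hat\chi$ are bounded as in Lemmas~\ref{L:slow} and~\ref{L:PB}. So they converge locally along subsequences, with an arbitrarily small loss in the H\"older exponent. The limits solve the limiting problems, which have unique solutions. All kernels decay exponentially, so $\hat e$, $E$, $M$ and $F$ converge locally uniformly. The equation $L\hat v=F$ then passes to the limit in distributions.

The theorem of Fan and Glicksberg \cite{Fan,Gli} states that a map with closed graph from a nonempty compact convex subset of a locally convex Hausdorff space to its nonempty convex subsets has a fixed point. Hence \eqref{E:system} has a solution in $\mathfrak B$. This yields a solution of \eqref{E:neumann} and \eqref{E:bernoulli}, the latter in the sense of distributions.

The solution is smooth. Suppose that $\tau\in C^\rho_{\rm loc}$ with $\rho\in\frac12+\mathbb N$. Then $Z,\ell\in C^{\rho+1}_{\rm loc}$, and $\chi\in C^{\rho+2}_{\rm loc}$ by Schauder theory. So \eqref{E:bernoulli} gives $\theta\in C^{\rho+1}_{\rm loc}$. Boundary regularity for the harmonic function $\Im W$ gives $\tau\in C^{\rho+1}_{\rm loc}$. Induction applies.

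By Lemma~\ref{L:geometry}, $|\Im W|\lesssim\eps$. So $\Re Z'>0$ on the closed strip, and $Z$ is injective there. Also $\Im Z/\eta\asymp H\asymp\eps^{2/3}\cosh s$, and $\Re Z\to\pm\infty$ as $\xi\to\pm\infty$. Therefore $Z$ maps the strip onto $\{|r|<h(x)\}$, where $h$ is smooth, even and positive, $|h'|=|\tan\theta|\lesssim\eps$, and $\min h\asymp\eps^{2/3}$. The induced map $\overline{\mathcal C}\to\overline\Omega$ is a diffeomorphism. Thus $\phi=\chi+|\x|^2/3$ is smooth and \eqref{E:profile} holds.

\subsection{The far field}
We complete the proof of Theorem~\ref{T:main}. Now $\eps$ is fixed, constants may depend on it, and $s\to+\infty$. We have $x\asymp H\asymp\bar B^{1/2}\asymp e^s$ and $M\asymp x^3$. The quantities $Y-Y_+$, $\omega$, $u$, $\nabla\hat\chi/Q$ and $M^{1/2}\tilde v$ are all $O(x^{-5/4})$. Hence $\theta=\eps+O(x^{-5/4})$. By \eqref{E:bernoulli} and \eqref{E:sinh}, $\theta'=O(1+M|\tilde v|)=O(x^{1/4})$. This gives the claims on $h'$ and $h''$.

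Up to relative errors $O(x^{-5/4})$, \eqref{E:limits} gives
\[
Z=\tfrac3{\sqrt2}\bar B^{1/2}e^{i\eps\eta},\qquad Z'=He^{i\eps\eta},\qquad\chi_\xi-i\chi_\eta=-\sqrt2\,Q.
\]
The leading terms cancel in $\phi_\xi-i\phi_\eta=\chi_\xi-i\chi_\eta+\frac23\bar ZZ'$. Dividing by $|Z'|$, we get $|\nabla_\x\phi|=O(x^{-1/4})$. On the surface $\x\cdot n=\frac32\p_n\phi$, so $h-xh'=O(x^{-1/4})$. This completes \eqref{E:far}.

Parametrize the far part of a meridian of the surface by $R=|\x|$. The last condition in \eqref{E:euler} reads
\[
\tfrac23\x\cdot\nabla_\x\phi-\tfrac13\phi=\kappa+\tfrac12|\nabla_\x\phi|^2=O(R^{-1/2}).
\]
Since $\x\cdot n=O(R^{-1/4})$, we have $\x\cdot\nabla_\x\phi=R\,d\phi/dR+O(R^{-1/2})$. Integrating, we find that $\phi=A_1R^{1/2}+O(R^{-1/2})$ on the surface, for some constant $A_1$. Take $A=A_1/\mathrm P_{1/2}(\cos\eps)$. Then $\phi-\phi_*$ is harmonic in $\Omega\cap\{x>1\}$, is bounded on the boundary of this set, and is $O(x^{3/4})$. Compare it with the harmonic functions $\pm(C+\varkappa x)$ and let $\varkappa\downarrow0$. This shows that it is bounded. By symmetry it is bounded in all of $\Omega$. \qed

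\appendix

\section{A pointwise estimate}
Sobolev's inequality loses a factor $M^{1/2}$ on functions that oscillate at frequency $M$. The equation prevents this loss.

\begin{lemma}\label{L:local}
Let $M_*\geq1$, and let $M$ be Lipschitz on $\R$ with $M\asymp M_*$ and $|M'|\lesssim M_*$. If $v,f\in L^2(\R)$ are real and $\Lambda v-Mv=f$, then
\[
\|v\|_{L^\infty}+M_*^{-1/2}\|v\|_{C^{1/2}}\lesssim\|v\|_{L^2}+\|f\|_{L^2}=:\mathcal A.
\]
\end{lemma}

\begin{proof}
By the equation, $v\in H^1$. The operators $\mathcal J=\p_\xi\Lambda^{-1}$ and $\Lambda-D^2\Lambda^{-1}$ are bounded on $L^2$. With $z=\mathcal Jv$,
\begin{alignat*}{2}
v'&=Mz+f_1,&\qquad f_1&=\mathcal Jf+M[M^{-1},\mathcal J](\Lambda v-f),\\
z'&=-Mv+f_2,&f_2&=-f+(\Lambda-D^2\Lambda^{-1})v.
\end{alignat*}
Now $[M^{-1},\mathcal J]\Lambda=-(M^{-1})'+\mathcal J[\Lambda,M^{-1}]$, and $\Lambda-|D|$ is bounded. Calder\'on's theorem \cite{Cal} states that $[|D|,\psi]$ has norm at most $C\|\psi'\|_{L^\infty}$ on $L^2$. Hence $\|f_1\|_{L^2}+\|f_2\|_{L^2}\lesssim\mathcal A$. Integrating $(v^2+z^2)'=2vf_1+2zf_2$ gives $|v|+|z|\lesssim\mathcal A$. Therefore, for $y>0$,
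\[
|v(\xi+y)-v(\xi)|\lesssim\mathcal A\min(1,\,M_*y+y^{1/2})\lesssim\mathcal A\,(M_*y)^{1/2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{CCFGG12}

\bibitem[ABZ11]{ABZ} T.~Alazard, N.~Burq, and C.~Zuily, \emph{On the water-wave equations with surface tension}, Duke Math. J. \textbf{158} (2011), 413--499.

\bibitem[Bea91]{Bea} J.~T. Beale, \emph{Exact solitary water waves with capillary ripples at infinity}, Comm. Pure Appl. Math. \textbf{44} (1991), 211--257.

\bibitem[BGB15]{BGB} C.~T. Bartlett, G.~A. G\'en\'ero, and J.~C. Bird, \emph{Coalescence and break-up of nearly inviscid conical droplets}, J. Fluid Mech. \textbf{763} (2015), 369--385.

\bibitem[Cal65]{Cal} A.~P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{53} (1965), 1092--1099.

\bibitem[CCFGG12]{CCFGG} A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, and J.~G\'omez-Serrano, \emph{Finite time singularities for water waves with surface tension}, J. Math. Phys. \textbf{53} (2012), 115622.

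\bibitem[CCGGP26]{CCGGP} A.~Carballeira, G.~Castro-L\'opez, E.~Garc\'ia-Ju\'arez, J.~G\'omez-Serrano, and M.~Pasquariello, \emph{Self-similar solutions for capillary water waves}, arXiv:2611.31192.

\bibitem[CHS10]{CHS} H.~Christianson, V.~M. Hur, and G.~Staffilani, \emph{Strichartz estimates for the water-wave problem with surface tension}, Comm. Partial Differential Equations \textbf{35} (2010), 2195--2252.

\bibitem[Cop78]{Cop} W.~A. Coppel, \emph{Dichotomies in stability theory}, Lecture Notes in Math. 629, Springer, 1978.

\bibitem[Cra57]{Cra} G.~D. Crapper, \emph{An exact solution for progressive capillary waves of arbitrary amplitude}, J. Fluid Mech. \textbf{2} (1957), 532--540.

\bibitem[CS97]{CS} Y.-J. Chen and P.~H. Steen, \emph{Dynamics of inviscid capillary breakup: collapse and pinchoff of a film bridge}, J. Fluid Mech. \textbf{341} (1997), 245--267.

\bibitem[DHL98]{DHL} R.~F. Day, E.~J. Hinch, and J.~R. Lister, \emph{Self-similar capillary pinchoff of an inviscid fluid}, Phys. Rev. Lett. \textbf{80} (1998), 704--707.

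\bibitem[Fan52]{Fan} K.~Fan, \emph{Fixed-point and minimax theorems in locally convex topological linear spaces}, Proc. Nat. Acad. Sci. U.S.A. \textbf{38} (1952), 121--126.

\bibitem[Gli52]{Gli} I.~L. Glicksberg, \emph{A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points}, Proc. Amer. Math. Soc. \textbf{3} (1952), 170--174.

\bibitem[HK23]{HK} Y.~Huang and A.~Karakhanyan, \emph{The well-posedness of cylindrical jets with surface tension}, arXiv:2311.13748.

\bibitem[H\"or85]{Hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators IV}, Springer, 1985.

\bibitem[Hur12]{Hur} V.~M. Hur, \emph{Gain of regularity for water waves with surface tension}, arXiv preprint, October 2012.

\bibitem[KM83]{KM} J.~B. Keller and M.~J. Miksis, \emph{Surface tension driven flows}, SIAM J. Appl. Math. \textbf{43} (1983), 268--277.

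\bibitem[Lee74]{Lee} H.~C. Lee, \emph{Drop formation in a liquid jet}, IBM J. Res. Develop. \textbf{18} (1974), 364--369.

\bibitem[LL03]{LL} D.~Leppinen and J.~R. Lister, \emph{Capillary pinch-off in inviscid fluids}, Phys. Fluids \textbf{15} (2003), 568--578.

\bibitem[LY26]{LY} T.~Luo and S.~Yang, \emph{Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow}, arXiv:2610.23605.

\bibitem[OS01]{OS} H.~Okamoto and M.~Sh\=oji, \emph{The mathematical theory of permanent progressive water-waves}, World Scientific, 2001.

\bibitem[Ray78]{Ray} Lord Rayleigh, \emph{On the instability of jets}, Proc. London Math. Soc. \textbf{10} (1878), 4--13.

\bibitem[SL04]{SL} A.~Sierou and J.~R. Lister, \emph{Self-similar recoil of inviscid drops}, Phys. Fluids \textbf{16} (2004), 1379--1394.

\bibitem[SY26]{SY} C.~Shao and H.~Yang, \emph{Local invariant structures in the dynamics of capillary water jet}, arXiv:2602.23064.

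\bibitem[TK90]{TK} L.~Ting and J.~B. Keller, \emph{Slender jets and thin sheets with surface tension}, SIAM J. Appl. Math. \textbf{50} (1990), 1533--1546.

\bibitem[Whe26]{Whe} G.~Wheeler, \emph{Pinchoff by surface diffusion}, arXiv:2608.21882.

\bibitem[Yan24]{Yan} H.~Yang, \emph{Cauchy problem for cylinder-like capillary jets}, arXiv:2410.12506.

\bibitem[Zhu24]{Zhu} H.~Zhu, \emph{Propagation of singularities for gravity-capillary water waves}, Anal. PDE \textbf{17} (2024), 281--344.

\end{thebibliography}

\end{document}
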